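\documentclass[12pt]{amsart}
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\O{\mathcal O}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cF{\mathcal F}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fe{\mathfrak e}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\DT{\mathrm{DT}}
\newcommand\PT{\mathrm{PT}}
\newcommand\vir{\mathrm{vir}}
\newcommand\nil{\mathrm{nil}}
\newcommand\IC{\mathrm{IC}}
\newcommand\git{/\!\!/}
\DeclareMathOperator{\Sym}{Sym}
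\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}

\title[DT/PT correspondence and $E(5|10)$]
{The $K$-theoretic DT/PT correspondence \\ as induction of $E(5|10)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
$K$-theoretic DT and PT invariants are Euler characteristics of twisted virtual structure sheaves. We study the cohomology groups of these sheaves. In the quiver model of any Cohen-Macaulay curve in $\C^3$, and in its analogue of any rank, we show that the DT and PT cohomologies are modules over two nested halves of Kac's exceptional Lie superalgebra $E(5|10)$. Our main theorem states that the DT module is induced from the PT module.

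For Hilbert schemes of points on $\C^4$ with Nekrasov's insertion, twisted by any non-zero polynomial $f$, the same argument gives the vacuum module attached to the Calabi-Yau 5-fold $uv=f$.

As an application, the whole of $E(5|10)$ acts on the DT cohomology of points on $\C^3$, once the perturbative factor is included. This realizes the hidden five-fold symmetry of Nekrasov's formula by a Lie superalgebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $K$-theoretic invariants of Nekrasov-Okounkov \cite{NO} and their counterparts on Calabi-Yau 4-folds \cite{Nek, CKM, OT} are Euler characteristics of a twisted virtual structure sheaf $\widehat\O^{\vir}$. Two identities govern the contribution of points:
\begin{itemize}
\item Nekrasov's formulae on $\C^3$ and $\C^4$, proved by Okounkov \cite{O} and Kool-Rennemo \cite{KR}, express the generating series of Hilbert schemes of points as a plethystic exponential. On $\C^3$, the answer is symmetric in five variables, up to a simple factor.
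\item The DT/PT correspondence \cite{NO, CKM} says that this exponential is the ratio of the DT vertex and the PT vertex. For 3-folds it was proved by Kuhn-Liu-Thimm \cite{KLT}.
\end{itemize}
We lift both identities to cohomology. Each becomes the Poincar\'e-Birkhoff-Witt (PBW) theorem for an induced module.

\subsection{Virtual cohomology} \label{sec:intro1}

Let $\cF$ be a coherent sheaf on $\C^3$ with a resolution
$$
0 \to \O^{b} \xrightarrow{\ \varphi\ } \O^{a} \to \cF \to 0, \qquad r:=a-b.
$$
The main example is the ideal sheaf $I_C$ of a Cohen-Macaulay curve. Reflexive sheaves are another. We lift the entries of $\varphi$ to non-commutative polynomials. Let $V=\C^n$, $G=\mathrm{GL}(V)$, $\fg=\mathrm{End}(V)$, and
\begin{equation} \label{defW}
\begin{split}
Y_n &:= \fg^3\oplus V^a\oplus (V^*)^b \ni (B_1,B_2,B_3,I,J), \\
W &:= \tr B_1[B_2,B_3]+\sum_{i,j} J_j\,\varphi_{ij}(B)\,I_i.
\end{split}
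\end{equation}
A point is \emph{DT stable} if the $I_i$ generate $V$ under the matrices $B$. It is \emph{PT stable} if the $J_j$ generate $V^*$. Both stable quotients are smooth, and have a projective morphism $\pi$ to $Y_n\git G$. On the critical locus of $W$, the sheaf $\widehat\O^{\vir}$ is represented by $(\Omega^\bullet,dW\wedge)$, up to a shift and a character \cite{O}.

In the DT critical locus, the equation $J=0$ cuts out $\Quot(\cF,n)$. In the PT critical locus, $I=0$ cuts out $\Quot(\mathcal Ext^1(\cF,\O),n)$. For $\cF=I_C$, these parametrize subschemes and stable pairs with underlying curve $C$. In Section \ref{sec:tame}, we define an open subset $S_n\subseteq Y_n\git G$ which contains the images of both. It is the whole space when $b=0$.

\begin{definition}
We define
$$
\DT(\cF):=\bigoplus_{n\geqslant 0}\Gamma\big(S_n,\ R^\bullet\pi_*(\Omega^\bullet,dW\wedge)\big)
$$
using the DT quotients, and $\PT(\cF)$ using the PT quotients. The choice of $\varphi$ is omitted from the notation.
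\end{definition}

For a toric curve with three arbitrary legs, the characters of these direct images are the normalized $K$-theoretic DT and PT vertices (Appendix \ref{app}).

\subsection{The Lie superalgebra $E(5|10)$}

Let $Z$ be a smooth 5-fold with a volume form $\mathrm{vol}$. The Lie superalgebra $E(Z)$ has as even part the divergence free vector fields, and as odd part the closed 2-forms. Vector fields act by Lie derivative, and the odd bracket is defined by
$$
\iota_{[\omega,\omega']}\mathrm{vol}=\omega\wedge\omega'.
$$
Then $E(\C^5)$ is the polynomial form of Kac's algebra $E(5|10)$ \cite{Kac}.

Put $\fe:=E(\C^4\times\C^*)$, with volume form $dx_1\,dx_2\,dx_3\,dx_4\,dz/z$. It is graded by powers of $z$. For $n\neq0$, the elements of $\fe_n$ are
$$
z^n\big(\eta-\tfrac1n\,\mathrm{div}(\eta)\,z\partial_z\big)+d(z^n\alpha),
$$
where $\eta$ is a vector field and $\alpha$ is a 1-form on $\C^4$. Multiplying $\eta$ and $\alpha$ by functions makes $\fe_n$ a free $\O(\C^4)$-module of rank $4|4$.

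For $0\neq f\in\O(\C^4)$, consider the Calabi-Yau 5-fold
$$
Z_f:=\{uv=f(x)\}\setminus\{u=v=0\}.
$$
Its open subset $v\neq0$ is $\C^4\times\C^*$, with $z=v^{-1}$. Therefore $\fk^f:=E(Z_f)$ is a graded subalgebra of $\fe$. Comparing with the chart $u=fz\neq0$ gives
\begin{equation} \label{kn}
\fk^f_n=f^n\fe_n \quad (n>0), \qquad \fk^f_n=\fe_n \quad (n<0).
\end{equation}
We write $\fk^f_+\subseteq\fe_+$ for the parts of positive degree. For $f=x_4$, the variety $Z_f$ is $\C^5$ minus a subset of codimension two, so $\fk^f=E(5|10)$.

\subsection{DT/PT correspondence}

Our main result is the following.

\begin{theorem} \label{main}
Let $\cF$ be as above and $f=x_4^r$. Hall correspondences define an action of $\fe_+$ on $\DT(\cF)$ and an action of $\fk^f_+$ on $\PT(\cF)$. There is a canonical $\fk^f_+$-equivariant embedding $\PT(\cF)\hookrightarrow\DT(\cF)$, and it induces an isomorphism
$$
U(\fe_+)\otimes_{U(\fk^f_+)}\PT(\cF)\ \xrightarrow{\ \sim\ }\ \DT(\cF).
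$$
In particular, $\DT(\cF)\cong\Sym(\fe_+/\fk^f_+)\otimes\PT(\cF)$. These isomorphisms already hold for the underlying sheaves on the spaces $S_n$.
\end{theorem}

For $\cF=I_C$, the algebra acting on stable pairs is the positive half of $E(5|10)$ itself. The grading is given by the action $(u,v)\mapsto(qu,q^{-1}v)$ on $\C^5$, which is the box counting torus of \cite{NO}.

\subsection{Nekrasov genus}

The Hilbert scheme $\Hilb^n(\C^4)$ is the zero locus of an isotropic section of an orthogonal bundle on the non-commutative Hilbert scheme. Let $\mathcal K$ be the associated two-periodic spinor complex and $V$ the tautological bundle. The Nekrasov genus of \cite{Nek, CKM} is the Euler characteristic of $\mathcal K\otimes\Lambda^\bullet(V^*\otimes y)$, up to a sign and the factor $y^{-n/2}$ \cite{KR, Cao}.

A polynomial $f\in \O(\C^4)$, lifted to non-commuting variables, gives a section $f(B)I$ of $V$. Adding its Koszul differential, we define
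$$
M^f:=\bigoplus_{n\geqslant0}\mathbb H\big(\mathcal K\otimes(\Lambda^\bullet V^*,\iota_{f(B)I})\big).
$$
If $f$ is homogeneous for the Calabi-Yau torus, the character of $M^f$ is the Nekrasov genus with $y$ equal to the weight of $f$. For $f=x_4$, we have $M^f=\DT(\O_{\C^3})$, which lifts the dimensional reduction $y=t_4$ of \cite{CKM}.

\begin{theorem} \label{points}
For every $f\neq0$, there is an isomorphism of $\fe_+$-modules
$$
M^f\cong U(\fe_+)\otimes_{U(\fk^f_+)}\C.
$$
\end{theorem}

The hypersurface $f=0$ may be singular, reducible, or non-reduced.

\subsection{Application: hidden symmetry}

\begin{corollary} \label{hidden}
The space $M^f\otimes\Sym(\fe_0/\fk^f_0)$ is isomorphic to the vacuum module $U(\fe)\otimes_{U(\fk^f)}\C$, in such a way that $M^f$ is the $\fe_+$-submodule generated by the vacuum. For $f=x_4$, it follows that $E(5|10)\supseteq\mathfrak{sl}_5$ acts on
$$
\bigoplus_{n\geqslant0}\mathbb H\big(\Hilb^n(\C^3),\widehat\O^{\vir}\big)\otimes\Sym(\fe_0/\fk^f_0).
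$$
In this case, if $s_1,\ldots,s_5$ are the weights of $x_1,x_2,x_3,u,v$, with product $1$, then
$$
\ch(\fe/\fk^f)=1+\frac{\sum_{i=1}^5(s_i-s_i^{-1})}{\prod_{i=1}^5(1-s_i)},
$$
expanded in powers of $q=s_5^{-1}$.
\end{corollary}

The factor $\Sym(\fe_0/\fk_0^f)$ is the perturbative term which makes Nekrasov's formula symmetric.

\begin{remark}
We treat curves only after dimensional reduction to $\C^3$. The 4-fold vertex of \cite{CKM} with non-empty legs and general $y$ is not covered. In Corollary \ref{hidden}, the positive half acts by correspondences, while the rest of the action is constructed algebraically.
\end{remark}

\subsection{Relations with other works}

The closest earlier work is by Cao \cite{Cao}. He constructs the Hall algebra of points on $\C^4$ and shows that it is the enveloping algebra of a BPS Lie superalgebra. He computes the character of the latter and deduces Nekrasov's formula from a Kempf-Ness stratification. We use his PBW theorem. We also need the BPS Lie superalgebra explicitly, and work it out in Section \ref{sec:bps}. Its analogue in vanishing cycle cohomology is due to Davison \cite{D2}.

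The expectation that $E(5|10)$ should appear comes from physics. Raghavendran-Saberi-Williams \cite{RSW} identify it with the symmetry algebra of twisted eleven dimensional supergravity, up to a central extension, and match its character with Nekrasov's index. Hahner-Paquette \cite{HP} relate this theory to a twisted matrix model in the large rank limit.

Framed quivers built from resolutions appear in \cite{GLY, BR}. For a line, Davison-Ricolfi \cite{DR} prove a motivic DT/PT correspondence. P\u adurariu-Toda \cite{PaT} prove a categorical one for local quiver models, in the form of a semiorthogonal decomposition. Wall-crossing for equivariant DT4 invariants is developed in \cite{BKLT}.

The main step in the proof of Theorem \ref{main} is Proposition \ref{free}. The points of a stable pair lie in a subset of $\C^4$ of codimension at least two, and this forces the wall-crossing sequence to split.

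\section{Hall formalism}

Throughout, symmetric algebras, tensor products, and commutators are taken in the super sense.

\subsection{Models}

A \emph{model} consists of a product $G$ of general linear groups, a representation $Y$, an invariant polynomial $W$ on $Y$, and an equivariant polynomial map
$$
\nu:X:=Y\times\fg\to Y, \qquad dW(\nu)=0, \qquad \nu(0,\xi)=0.
$$
Here $\xi$ denotes the element of $\fg=\mathrm{Lie}(G)$. A model defines a two-periodic complex
$$
K:=\big(\O_X\otimes\Lambda^\bullet Y^*,\ D=dW\wedge+\iota_\nu\big),
$$
which is locally contractible outside the zero locus of $(dW,\nu)$. For an invariant open subset $X'\subseteq X$, we put $H(X'):=\mathbb H(X',K)^G$.

We speak of a \emph{Cartan model} if $\nu$ is the infinitesimal action of $\xi$. Then $K$ is $\Z$-graded, with $Y^*\subseteq \Lambda^\bullet Y^*$ in degree 1 and the coordinates of $\xi$ in degree 2.

\begin{lemma} \label{cartan}
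In a Cartan model, let $Y'\subseteq Y$ be an open subset which is a principal $G$-bundle over a variety $R$. Then $H(Y'\times\fg)=\mathbb H(R,(\Omega_R^\bullet,dW\wedge))$.
\end{lemma}
\begin{proof}
The pull-back of $\Omega^1_R$ is the kernel of the surjection $\Omega^1_{Y'}\to\fg^*\otimes\O$. Hence the pull-back of $\Omega_R^p$ is resolved by $\Omega^p_{Y'}\to\Omega_{Y'}^{p-1}\otimes\fg^*\to\cdots\to\O\otimes\Sym^p\fg^*$, with differential $\iota_\nu$. These resolutions are compatible with $dW\wedge$.
\end{proof}

We use three families of models with $G=\mathrm{GL}(V)$, in which we also write $B_4:=\xi$.
\begin{itemize}
\item[(0)] The Cartan model with $Y=\fg^3$ and $W=\tr B_1[B_2,B_3]$. We write $A_n:=H(X)$.
\item[(I)] The Cartan model \eqref{defW}.
\item[(II)] The model with $Y=\fg^3\oplus V$, $W=\tr B_1[B_2,B_3]$, and $\nu=([B_4,B_i],f(B)I)$.
\end{itemize}
In cases (I) and (II), we write $X_n:=X$ and $N_n:=H(X_n)$. Let $X_n^{\DT}$ and $X_n^{\PT}$ be the stable loci, defined as in Section \ref{sec:intro1} but using all four matrices.

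In case (I), we have $[B_4,B_i]=0$, $B_4I=0$, and $JB_4=0$ on the zero locus of $\nu$. There it does not matter whether we use three or four matrices. So $H(X_n^{\DT})$ and $H(X_n^{\PT})$ are the cohomology of $(\Omega^\bullet,dW\wedge)$ on the two quotients, by Lemma \ref{cartan}. In case (II), we have $\bigoplus_n H(X_n^{\DT})=M^f$, because $\mathcal K$ descends from the complex of model (0) (see Section \ref{sec:sym}).

\subsection{Hall maps}

We follow \cite[Sect.~3]{Cao}, which adapts \cite{KS}. Let $\lambda$ be a cocharacter of $G$, with parabolic subgroup $P$ and Levi subgroup $L$. Superscripts indicate $\lambda$-weights, so $\mathrm{Lie}(P)=\fg^{\geqslant0}$ and $\fl:=\mathrm{Lie}(L)=\fg^0$. The fixed locus $X^0$ is a model for $L$, with complex $K^0$.

Let $c:=\dim Y^{<0}$. The projective morphism
$$
p:G\times_PX^{\geqslant0}\to X
$$
has relative dimension $-c$ and relative canonical bundle $\omega_p=\det(Y/Y^{\geqslant0})$. Let $\theta$ be a volume form on $Y/Y^{\geqslant0}$. On $X^{\geqslant0}$, the function $W$ is pulled back from $X^0$, and $\nu$ takes values in $Y^{\geqslant0}$ and lifts $\nu|_{X^0}$. Therefore $w\mapsto\theta^{-1}\otimes(\theta\wedge w)$ is an even chain map from the pull-back of $K^0$ to $\omega_p[-c]\otimes p^*K$. Composing with the trace of $p$ gives
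$$
\mu_\lambda:H(X^0)\to H(X).
$$

This map is linear over $\O(X)^G$. It commutes with each operator $dW'\wedge$ or $\iota_{\nu'}$ which anticommutes with $D$, for $W'$ invariant and $\nu'$ equivariant. In a Cartan model, it has degree $2c-2\dim\fg^{<0}$.

Put $\Lambda_G:=\O(\fg)^G$, $\delta:=\det(\ad\xi|_{\fg^{<0}})\in\Lambda_L$, and $\Lambda^\circ:=\Lambda_L[\delta^{-1}]$. Since $\Lambda^\circ$ is \'etale over $\Lambda_G$, the module $H(X^0)[\delta^{-1}]$ is a direct summand of $\Lambda^\circ\otimes_{\Lambda_G}H(X^0)$. We obtain maps
$$
H(X^0)[\delta^{-1}]\xrightarrow{\ \mu_\lambda\ }\Lambda^\circ\otimes_{\Lambda_G}H(X)\xrightarrow{\ \res\ }H(X^0)[\delta^{-1}],
$$
where $\res$ restricts functions and forms. Let $\varepsilon\in\O(X^0)^L$ be the determinant of the derivative of $\nu$ on $Y^{<0}$.

\begin{lemma} \label{loc}
\emph{(i)} The composition is multiplication by $\pm\varepsilon/\delta$, with a sign independent of $W$ and $\nu$.

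\emph{(ii)} In a Cartan model, $\res$ is bijective after inverting $\det(\xi|_{Y^{\neq0}})$.
\end{lemma}
\begin{proof}
Let $\fl^\circ:=\{\delta\neq0\}\subseteq\fl$. The base change of $X$ to $\Lambda^\circ$ is $G\times_L(Y\times\fl^\circ)$. On the component corresponding to our summand, $p$ is induced by the inclusion $Y^{\geqslant0}\times\fl^\circ\subseteq Y\times\fl^\circ$. The conjugation maps $P\times_L\fl^\circ\to\fg^{\geqslant0}$ and $G\times_L\fl^\circ\to\fg$ have Jacobians $\pm\delta$ and $\pm\delta^2$. So the trace of $p$ is $\pm\delta^{-1}$ times the trace of this inclusion.

Let $y_1,\ldots,y_c$ be coordinates on $Y^{<0}$, and define $D_j$ by
$$
D|_{y_{j+1}=\cdots=y_c=0}=D|_{y_j=\cdots=y_c=0}+y_jD_j.
$$
The trace of the inclusion is the composition of the connecting maps for the successive hyperplanes $y_j=0$. It sends $\theta\wedge w$ to $\pm D_c\cdots D_1(\theta\wedge w)$. At a point of $X^0$, the operator $D_j$ is contraction with $\partial\nu/\partial y_j\in Y^{<0}$, plus wedge product with an element of $(Y^{>0})^*$. After restricting forms to $Y^0$, only the product of the contractions survives. It gives $\pm\varepsilon w$, which proves (i).

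For (ii), regard $K$ on $Y\times\fl^\circ$ as a double complex with differentials $\iota_\nu$ and $dW\wedge$. It has finitely many terms in each total degree. Where $\xi$ is invertible on $Y^{\neq0}$, the factor of $(K,\iota_\nu)$ belonging to $Y^{\neq0}$ is the Koszul resolution of the origin. Hence $\res$ is a quasi-isomorphism for $\iota_\nu$, and then also for $D$.
\end{proof}

We normalize $\mu_\lambda$ so that the sign in (i) is $+$. Let $\rho:H(X)\to\Lambda_G$ be restriction to the origin of $Y$. Summing (i) over the Galois conjugates of the summand gives the shuffle formula
\begin{equation} \label{shuffle}
\rho(\mu_\lambda w)=\sum_{\sigma}\sigma\big(\rho(\varepsilon w)/\delta\big),
\end{equation}
where $\sigma$ runs over the Weyl group of $G$ modulo that of $L$.

Hall maps are transitive: if $\lambda'$ is a cocharacter of $L$, then $\mu_\lambda\mu_{\lambda'}=\mu_{k\lambda+\lambda'}$ for $k\gg0$. Indeed, the forms $\theta$ multiply, and traces are compatible with composition and flat base change, as in \cite[Thm.~3.5]{Cao}. This proves the identity up to a sign independent of $W,\nu$. The sign is $+$, because the right hand side of \eqref{shuffle} is transitive, and is non-zero for $W=0$ and $\nu$ the Euler vector field.

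Consequently, $A:=\bigoplus A_n$ is an associative algebra and $N:=\bigoplus N_n$ is an $A$-bimodule. We write $*$ for all three products. For $V=V'\oplus V''$, the left action of $A_{\dim V'}$ uses the weights $(1,0)$, and the right action uses the weights $(-1,0)$. In case (I), we multiply the left action of $A_k$ by $(-1)^{kb}$.

\subsection{Stratifications}

The following is a form of Teleman's weight argument \cite{Tel}.

\begin{lemma} \label{strat}
Let $\star$ be $\DT$ or $\PT$. Suppose that, for all $m<n$, a subspace $Q_m\subseteq N_m$ maps isomorphically onto $H(X_m^\star)$. Then there is a long exact sequence
$$
\cdots\to\bigoplus_{m<n}Q_m\otimes A_{n-m}\to N_n\to H(X_n^\star)\to\cdots.
$$
The first map is the right action for $\DT$, and the left action for $\PT$.
\end{lemma}
\begin{proof}
Let $X_{n,m}$ be the locus where $I$ (for DT) or $J$ (for PT) generates a subspace of dimension $m$. Let $\lambda$ be the cocharacter defining the stated action of $A_{n-m}$ on $N_m$. The image of $p$ is the closed set $X_{n,\leqslant m}$. Away from $X_{n,<m}$, the map $p$ is a closed immersion. It identifies $X_{n,m}$ with $G\times_P(X^{0,\star}\times X^{>0})$, where $X^{0,\star}:=X_m^\star\times\mathfrak{gl}_{n-m}^4$.

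The local cohomology of $K$ along $X_{n,m}$ has an exhaustive increasing filtration with quotients $\Sym^j\mathcal N\otimes\omega_p[-c]\otimes p^*K$, for $j\geqslant0$, where $\mathcal N$ is the normal bundle. Their invariant cohomology is computed by taking $R\Gamma$ on $X^{0,\star}\times X^{>0}$, then Lie algebra cochains of $\fg^{>0}$, and then $L$-invariants. Only $\lambda$-weight zero contributes.

Now $\mathcal N$, $(X^{>0})^*$, and $(\fg^{>0})^*$ have negative weights. The space $\omega_p\otimes\Lambda^\bullet Y^*$ has weights $\leqslant0$, and its weight zero part is $\theta^{-1}\otimes\theta\wedge\Lambda^\bullet(Y^0)^*$. So the trace identifies the cohomology with supports in $X_{n,m}$ with
$$
H(X^{0,\star})=H(X_m^\star)\otimes A_{n-m}.
$$
The Hall map lifts $Q_m\otimes A_{n-m}$ to cohomology with supports in $X_{n,\leqslant m}$, compatibly with this identification. By induction on $m$, the cohomology with supports in $X_{n,<n}$ is $\bigoplus_{m<n}Q_m\otimes A_{n-m}$. The sequence is that of the open subset $X_n^\star\subseteq X_n$.
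\end{proof}

The proof is linear over invariant functions. It therefore applies equally to submodules $Q_m$, and to subsheaves over open subsets of the affine quotients.

\section{The BPS Lie superalgebra} \label{sec:bps}

The module $A_n$ is supported on $\Sym^n\C^4$. Let $\fb_n\subseteq A_n$ be the classes supported on the small diagonal, and $\fb:=\bigoplus_{n>0}\fb_n$.

\begin{theorem}[Cao {\cite[Lem.~1.2, Thm.~1.3]{Cao}}] \label{cao}
The subspace $\fb$ is closed under commutators. Symmetrization gives an isomorphism $\Sym(\fb)\to A$ of sheaves on the spaces $\Sym^n\C^4$. In particular, $A=U(\fb)$.
\end{theorem}

Our product agrees with Cao's up to signs depending on the dimensions. These signs form a 2-cocycle on $\Z_{\geqslant0}$, so they disappear after rescaling the $A_n$. In this section, we show that $\fb\cong\fe_+$.

\subsection{The BPS sheaf}

Separating the traces of the matrices gives
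$$
A_n=\Omega^\bullet(\C^3)[x_4]\otimes A_n', \qquad \fb_n=\Omega^\bullet(\C^3)[x_4]\otimes\fb_n', \qquad x_i:=\tfrac1n\tr B_i.
$$
Here $A_n'$ is defined using traceless matrices, and $\fb_n'$ is its part supported at the origin.

\begin{proposition} \label{one}
The space $\fb_n'$ is spanned by one class $p_n$, of degree $2n^2-2$.
\end{proposition}
\begin{proof}
Let $\mathcal M$ be a Hodge module on a variety with a function $W$. Embed the variety in a smooth one and extend $W$. The associated graded of the underlying filtered right $\mathcal D$-module is a coherent sheaf on the cotangent bundle. We pull it back along the section $dW$:
$$
\Phi(\mathcal M):=L(dW)^*\gr^F\mathcal M.
$$
On a smooth variety, the Koszul resolution of the zero section gives $\Phi(\Q)=(\Omega^\bullet,dW\wedge)$. The functor $\Phi$ commutes with external products. It also commutes with projective direct images. To see this, pull back Laumon's formula for $\gr^F$ of a direct image \cite{Lau} along $dW$, and use Saito's strictness and decomposition theorems \cite[Thm.~5.3.1]{Sai}.

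Write $\Sigma_n:=\fg^3\git G=\C^3\times\Sigma_n'$. Let $\IC_n$ and $\IC_n'$ be the intersection complexes of $\Sigma_n$ and $\Sigma_n'$. By \cite[Thm.~5.1]{D1}, the vanishing cycles of $\IC_n$ along $W$ form the constant perverse sheaf on $\C^3\times\{0\}$. So those of $\IC_n'$ are one-dimensional and supported at $0$.

Embed $\Sigma_n'$ in an affine space, equivariantly for scaling, with $W$ homogeneous. The characteristic variety of $\IC_n'$ annihilates the Euler vector field, so it meets the graph of $dW$ only over $W=0$. There the intersection is the support of the vanishing cycles \cite[Prop.~2.6]{Mas}, which is one point. By the index formula \cite[Thm.~2.1]{Mas}, the intersection multiplicity with the characteristic cycle is 1. Since $\gr^F\IC_n'$ is Cohen-Macaulay \cite[Lem.~5.1.13]{Sai}, the equations of the graph form a regular sequence on it. Hence
$$
\Phi(\IC_n')=\C, \qquad \Phi(\IC_n)=\Omega^\bullet_{\C^3}[3].
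$$

Next we approximate the stack by framed moduli spaces, as in \cite{DM}. Take model (I) with $b=0$ and $a$ large and even. Invariance under scalars gives $N_n=A_n$. The unstable locus in $Y_n$ has codimension at least $a$. So Lemma \ref{cartan} identifies $A_n$ with the cohomology of $\Phi(\pi_*\Q)$ in degrees $<a-1$, as modules over $\O(\Sigma_n)$. By Meinhardt-Reineke \cite[Sect.~4]{MR} and the decomposition theorem, we have, up to Tate twists,
$$
\pi_*\Q\cong\IC_n[-2n^2-1]\otimes H^*(\mathbb P^{an-1})\ \oplus\ \mathcal R.
$$
Here $\mathcal R$ is a sum of shifts of summands of the direct images of $\IC_{n_1}\boxtimes\cdots\boxtimes\IC_{n_\ell}$, with $\ell\geqslant2$, under the finite direct sum maps.

The cohomology of $\Phi(\mathcal R)$ thus consists of summands of free $\O(\C^{3\ell})$-modules. It has no non-zero element supported on $\C^3\times\{0\}$. Let $a\to\infty$ and compare ranks over $\O(\C^3)$ in each degree. We find that the part of $A_n'$ supported at $0\in\Sigma_n'$ is one-dimensional, of degree $2n^2-2$. This part contains $\fb_n'$. It is a submodule which is graded by polynomial degree, so all invariants of positive degree kill it. Therefore it equals $\fb_n'$.
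\end{proof}

In particular, an invariant function acts on $\fb_n$ through its restriction to scalar matrices.

\subsection{Non-vanishing of brackets}

The difference operators and the filtration in the next proof are standard in the theory of shuffle algebras \cite{FHHSY, SV}.

\begin{proposition} \label{nonzero}
We have $[\fb_1,\fb_{n-1}]\neq0$ for all $n\geqslant2$.
\end{proposition}
\begin{proof}
Fix $\beta\in\C\setminus\Z$. Let $\iota$ be contraction with the vector field $(B_1,-\beta B_2,(\beta-1)B_3)$, which preserves $W$. It is an odd derivation of $A$ and preserves $\fb$. By parity it kills $p_n$. So Theorem \ref{cao} gives
\begin{equation} \label{Hiota}
H(A,\iota)=\Sym\Big(\bigoplus_{n\geqslant1}\C[x_4]\,p_n\Big).
\end{equation}
We say that a class of degree $d$ in $A_n$ has \emph{weight} $d/2-n^2$. Weights add under the Hall product, and $x_4^kp_n$ has weight $k-1$.

Let $h$ be a variable of degree 2. Let $\widetilde A$ be the Hall algebra for the differential $D+h\iota$, modulo $h$-torsion. It is a free graded $\C[h]$-module. A cocycle for $D+h\iota$ reduces modulo $h$ to a class in $\ker\iota$. Moreover, if $Dw=0$, then $\iota w$ is a torsion class, because $h\iota w=(D+h\iota)w$. Hence $\widetilde A/h\widetilde A$ is a subquotient of \eqref{Hiota}.

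Put $g_k:=x_4^k\in\widetilde A_1$ and
$$
g_{n,k}:=\ad(g_0)^{n-1}(g_{k+n-1})\in\widetilde A_n \qquad (n\geqslant1,\ k\geqslant0).
$$
The class $g_{n,k}$ has weight $k-1$. We claim that the ordered monomials in these classes are linearly independent over $\C[h]$. Comparing Hilbert series with \eqref{Hiota}, they then form a basis of $\widetilde A$. So $g_{n,0}$ is not divisible by $h$, and the same iterated commutator in $A$ is a non-zero element of $[\fb_1,\fb_{n-1}]$.

To prove the claim, we may set $h=1$ by homogeneity. By \eqref{shuffle},
$$
\rho(g_{k_1}*\cdots*g_{k_n})=\sum_{\sigma\in\mathfrak S_n}\sigma\Big(\prod_i\xi_i^{k_i}\prod_{i<j}\zeta(\xi_j-\xi_i)\Big), \quad \zeta(s):=\frac{(s+1)(s-\beta)(s+\beta-1)}{s}.
$$
Let $T_i$ be the shift $y_i\mapsto y_i+1$ in variables $y_1,\ldots,y_\ell$, and put
$$
E_k:=\sum_iy_i^k\prod_{j\neq i}\Big(1+\frac\beta{y_i-y_j}\Big)T_i.
$$

We compute the coefficient of $\prod_i T_i^{m_i}$ in $E_{k_1}\cdots E_{k_n}$. It is a sum over the orderings $\xi_1,\ldots,\xi_n$ of the set $\mathcal B=\{y_i+j:0\leqslant j<m_i\}$ in which each string $y_i,y_i+1,\ldots$ increases. Since $\zeta(-1)=0$, these are also the orderings which contribute to the shuffle product evaluated at $\mathcal B$. By telescoping, the term of an ordering is a fixed factor times
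$$
\prod_i\xi_i^{k_i}\prod_{i<j}{}^{\!\prime}\,\psi(\xi_j-\xi_i), \qquad \psi(s):=\frac{s(s+\beta-1)}{(s-1)(s+\beta)},
$$
where the second product runs over pairs in different strings. The ratio $\psi/\zeta=s^2/((s^2-1)(s^2-\beta^2))$ is even, and pairs within a string contribute a fixed non-zero product of values of $\zeta$. So the coefficient is $\rho(g_{k_1}*\cdots*g_{k_n})(\mathcal B)$ times a factor independent of the $k_i$. Therefore every relation among the $g_k$ also holds among the $E_k$.

Filter difference operators by the degree of their rational coefficients. The associated graded ring is commutative, with Poisson bracket $\{T_i,y_j\}=\delta_{ij}T_i$. The operator corresponding to $g_{n,k}$ has symbol
$$
\frac{(k+n-1)!}{k!}\sum_iy_i^kT_i^n.
$$
Any finite set of these power sums is algebraically independent for $\ell\gg0$. This proves the claim.
\end{proof}

\subsection{Symmetries} \label{sec:sym}

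Let $\mathbb U=\C^4$, with basis $e_1,\ldots,e_4$. The trace form and the wedge product make $\fg\otimes\Lambda^2\mathbb U$ a quadratic space. Identify $Y=\fg^3$ with the isotropic subspace $\fg\otimes(e_4\wedge\mathbb U)$. Then $\Lambda^\bullet Y^*$ is the spinor module, and the differential of model (0) is Clifford multiplication by $\sum_{i<j}[B_i,B_j]\otimes e_i\wedge e_j$.

Thus $\mathrm{SL}_4$ acts on $A$, through the spin group. It acts by algebra automorphisms (compare \cite[Rem.~3.3, Prop.~3.8]{Cao}). Indeed, $\theta\wedge$ identifies the spinor module of $\fl\otimes\Lambda^2\mathbb U$ with the annihilator of $\fg^{>0}\otimes\Lambda^2\mathbb U$. Such an identification is unique up to a scalar, and $\mathrm{SL}_4$ has no non-trivial characters.

Let $\fa\subseteq\fe_0$ be the span of $\partial_i$, $x_iz\partial_z$, $z\partial_z$, and the constant 2-forms on $\C^4$. For $n\neq0$, the algebra $U(\fa)/(z\partial_z-n)$ is the tensor product of the Weyl algebra of $\C^4$ and the Clifford algebra of $\Lambda^2\mathbb U^*\cong\Lambda^2\mathbb U$. We let $\fa$ act on $A_n$ as follows:
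\begin{itemize}
\item $z\partial_z$ acts by $n$, and $x_iz\partial_z$ acts by $\tr B_i$;
\item $\partial_i$ acts by infinitesimal translation of $B_i$ by the identity matrix;
\item a constant 2-form $\omega$ acts by Clifford multiplication with $\mathrm{id}_V\otimes\omega$.
\end{itemize}
These operators commute with $D$ in the super sense, and with the Hall maps. So $\fa$ acts on $A$ by derivations, preserving $\fb$.

\begin{proposition} \label{ident}
There is an $\mathrm{SL}_4$-equivariant isomorphism of graded Lie superalgebras $\fb\cong\fe_+$ which is $\O(\C^4)$-linear in each degree.
\end{proposition}
\begin{proof}
By Proposition \ref{one}, both $\fb_n$ and $\fe_n$ are the irreducible $\fa$-module $\O(\C^4)\otimes\mathbb S$. Here $\mathbb S$, the common kernel of the $\partial_i$, is the 8-dimensional spinor module. As a representation of $\mathrm{SL}_4$, it is $\mathbb U\oplus\mathbb U^*$.

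In both cases the even part is $\mathbb U$. For $\fe_n$ this is clear. For $\fb_n$, the even class $p_n$ spans the annihilator of $e_4\wedge\mathbb U$ in $\mathbb S$, and the stabilizer of the line $\C e_4$ preserves no line in $\mathbb U^*$. We obtain even isomorphisms $\fb_n\cong\fe_n$, equivariant for $\fa$ and $\mathrm{SL}_4$ and unique up to scalars. They are $\O(\C^4)$-linear, because $x_iz\partial_z$ acts by $nx_i$ on both sides.

Passing to centre of mass and relative variables gives $\fe_m\otimes\fe_n\cong\fe_{m+n}\otimes(\Sym\mathbb U^*\otimes\mathbb S)$, with $\fa$ acting on the first factor. The second factor contains the trivial representation of $\mathrm{SL}_4$ exactly once, in $\mathbb U^*\otimes\mathbb U$. So the space of equivariant maps $\fe_m\otimes\fe_n\to\fe_{m+n}$ is one-dimensional. It is spanned by the bracket of $\fe$, since $[z^m\partial_1,z^nx_1\partial_2]=z^{m+n}\partial_2$. This bracket is surjective by irreducibility.

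The bracket of $\fb$ is therefore $c_{m,n}$ times that of $\fe$, for some constants $c_{m,n}$. By Proposition \ref{nonzero}, $c_{1,n}\neq0$. Rescaling the isomorphisms, we arrange $c_{1,n}=1$ for all $n$. The Jacobi identity in degrees $(1,m-1,n)$ then gives $c_{m,n}=1$, by induction on $m$.
\end{proof}

From now on, we identify $A=U(\fe_+)$. For $f\neq0$, multiplication by $\det f(B)$ is an algebra endomorphism $\tau$ of $A$, because the product is linear over invariant functions. It acts on $\fe_n$ by $f^n$. By \eqref{kn}, it restricts to an isomorphism
$$
\tau:\fe_+\xrightarrow{\ \sim\ }\fk^f_+.
$$

\section{Wall-crossing}

In Sections \ref{sec:tame}--\ref{sec:exch}, we work with model (I) and put $f=x_4^r$.

\subsection{The tame locus} \label{sec:tame}

A critical point $E$ of $W$ is a module over the Jacobi algebra of the framed quiver, of dimension 1 at the framing vertex. The unframed modules are the zero-dimensional sheaves on $\C^3$. So the composition factors of $E$ are points $\C_x$, with $x\in \C^3$, and one simple framed module. We call the latter the \emph{core} of $E$.

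The deformation complex of the critical locus at $E\oplus\C_x$ has the off-diagonal summand
$$
V\to V^3\oplus\C^b\to V^3\oplus\C^a\to V,
$$
in degrees $0,\ldots,3$. Its first cohomology is $\Ext^1(\C_x,E)$. This complex depends algebraically on $(E,x)$. It is an exact functor of $E$, if we omit $\C^a$ and $\C^b$ for unframed modules. For $E=\C_{x'}$ with $x'\neq x$, it is an acyclic Koszul complex.

\begin{definition}
We call $E$ \emph{tame} if $\Ext^1(\C_x,E)=0$ for general $x$. We define $S_n\subseteq Y_n\git G$ as the complement of the image of the critical points which are not tame.
\end{definition}

By the above, tameness is an open condition and depends only on the core. So $S_n$ is open, and the critical points lying over it are exactly the tame ones. If $I=0$ or $J=0$, the core has $V=0$. Then $\Ext^1(\C_x,E)=\ker\varphi(x)=0$ for general $x$, so $E$ is tame.

We regard $N_n$, $\DT_n:=H(X_n^{\DT})$, and $\PT_n:=H(X_n^{\PT})$ as quasi-coherent sheaves and restrict them to $S_n$. A product such as $A_k\otimes N_m$ is pushed forward along the finite direct sum map. Adding points does not change the core, so this is compatible with the restriction. Moreover, $\Gamma(S_{k+m},A_k\otimes N_m)=A_k\otimes\Gamma(S_m,N_m)$.

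\subsection{Splitting}

Let $N_n^{\nil}\subseteq N_n$ be the subsheaf on which the elements of $\Lambda_G$ of positive degree act nilpotently.

\begin{proposition} \label{free}
The restriction $N^{\nil}\to\PT$ and the left action $A\otimes N^{\nil}\to N$ are isomorphisms.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Lemma \ref{strat}, with $Q_m=N_m^{\nil}$, gives an exact sequence of $\O_{S_n}\otimes\Lambda_G$-modules
\begin{equation} \label{les}
\cdots\to N'\to N_n\to\PT_n\to N'[1]\to\cdots, \qquad N':=\bigoplus_{k\geqslant1}A_k\otimes\PT_{n-k}.
\end{equation}

The module $\PT_n$ is coherent, since $\pi$ is projective. Its support $\mathcal Z\subseteq S_n\times\Spec\Lambda_G$ has two properties.
\begin{itemize}
\item[(a)] All eigenvalues of $B_4$ vanish on $\mathcal Z$. This holds because $\PT_n$ is bounded in degree, by Lemma \ref{cartan}.
\item[(b)] At a point of $\mathcal Z$ with core $E_0$, every composition factor $\C_x$ satisfies $\Ext^1(\C_x,E_0)\neq0$. Indeed, the point comes from a PT stable module $E$. Such a module has no non-zero unframed submodule, so its socle is $E_0$. If $x$ lies in the support of $E/E_0$, then $\C_x$ is a submodule of $E/E_0$, and its preimage in $E$ is a non-split extension.
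\end{itemize}

By Theorem \ref{cao} and Proposition \ref{one}, $N'$ is a finite sum of direct summands of copies of
$$
N'':=\O\big((\C^4)^\ell\big)\otimes\PT_{n-k}, \qquad \ell\geqslant1.
$$
Consider the fibre $(\C^4)^\ell$ over a point of the support of $\PT_{n-k}$, with core $E_0$. On the preimage of $\mathcal Z$, the first point $(x,x_4)\in\C^3\times\C$ satisfies $x_4=0$ by (a), and $\Ext^1(\C_x,E_0)\neq0$ by (b). Since $E_0$ is tame, this preimage has codimension at least two in every fibre.

By the depth formula for a flat morphism with regular fibres, $N''$ has depth at least two along the preimage of $\mathcal Z$. Hence
$$
\mathcal Hom(\PT_n,N')=\mathcal Ext^1(\PT_n,N')=0.
$$
So the connecting maps in \eqref{les} vanish, and the resulting short exact sequence has a unique splitting $N_n=N'\oplus\PT_n$.

The second summand lies in $N_n^{\nil}$ by (a). The first meets $N_n^{\nil}$ trivially, because $x_4$ is a non-zero divisor on $N''$. Therefore $N_n^{\nil}$ is the second summand, and both claims follow.
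\end{proof}

\subsection{Exchanging the two actions} \label{sec:exch}

For $\gamma\in\fe_+$ and $w\in N$, define
\begin{equation} \label{adj}
\tau(\gamma)\cdot w:=\tau(\gamma)*w-(-1)^{|\gamma||w|}\,w*\gamma.
\end{equation}
Since $N$ is a bimodule, this is an action of the Lie superalgebra $\fk_+^f$.

\begin{proposition} \label{exch}
The action \eqref{adj} preserves $N^{\nil}$.
\end{proposition}
\begin{proof}
Formula \eqref{adj} defines a $\Lambda_G$-linear map $\fe_k\otimes N_m^{\nil}\to N_{k+m}$. Write $V=V'\oplus V''$ with $\dim V'=k$. The source is supported where $B_4$ has a single eigenvalue $t$ on $V'$ and is nilpotent on $V''$. We must show that the map vanishes near each such spectrum with $t\neq0$.

There we have $\delta\neq0$, and the support of the source contains only one point of $\Spec\Lambda_L$ over the given point of $\Spec\Lambda_G$. Also, $\xi$ is invertible on $Y^{\neq0}$. By Lemma \ref{loc}(ii), it suffices to show that the map vanishes after composing with $\res$.

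We apply Lemma \ref{loc}(i). For the left action, $Y^{<0}=(\fg^{<0})^3\oplus(V'^*)^b$. With our sign $(-1)^{kb}$, the composition is multiplication by $\delta^2\det(B_4|_{V'})^b$. For the right action, the cocharacter is inverted, $Y^{<0}=(\fg^{<0})^3\oplus(V')^a$, and we obtain $\delta^2\det(B_4|_{V'})^a$. Finally, $\tau$ is multiplication by $\det(B_4|_{V'})^{a-b}$. So the two terms of \eqref{adj} cancel.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
We identify $\PT=N^{\nil}$ and $N=A\otimes\PT$ by Proposition \ref{free}. By Proposition \ref{exch}, $\PT$ is a $\fk^f_+$-module. Under the identification $\PT=N/(A_+*N)$, the element $\tau(\gamma)$ acts by the Hall correspondence of $\gamma$, up to the sign in \eqref{adj}.

For $g\in A$, $w\in\PT$, and $\gamma\in\fe_+$, the right action is given by
\begin{equation} \label{right}
(-1)^{|\gamma||w|}\,(g\otimes w)*\gamma=g\,\tau(\gamma)\otimes w-g\otimes\tau(\gamma)\cdot w.
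\end{equation}
Consequently,
\begin{equation} \label{quot}
N/(N*A_+)=U(\fe_+)\otimes_{U(\fk^f_+)}\PT.
\end{equation}
It remains to identify the left hand side with $\DT$.

Let $\fm_k:=\bigoplus_{j<rk}x_4^j\,\Omega^\bullet(\C^3)\,p_k$. This is an $\O(\C^3)$-linear complement of $\fk^f_k$ in $\fe_k$. Embed $\Sym(\fm)$ in $A$ by symmetrization, and put
$$
Q:=\Sym(\fm)\otimes\PT\subseteq N.
$$
We claim that the right action $Q\otimes A\to N$ is an isomorphism. Filter both sides by the index $m$ of the factor $\PT_m$. This filtration is finite for each $n$, and the last term of \eqref{right} increases $m$. So the associated graded map is, up to Koszul signs, the tensor product of the identity of $\PT$ with
$$
\Sym(\fm)\otimes U(\fe_+)\to U(\fe_+), \qquad s\otimes g\mapsto s\,\tau(g).
$$
This is bijective by the PBW theorem for $\fe_+=\fm\oplus\fk_+^f$, which proves the claim.

Now suppose $Q_m\to\DT_m$ is an isomorphism for all $m<n$. By the claim, the first map in Lemma \ref{strat} for $\star=\DT$ is injective. Its image is $(N*A_+)_n$, and $Q_n$ is a complement. Hence $N_n\to\DT_n$ is surjective with kernel $(N*A_+)_n$, and $Q_n\to\DT_n$ is an isomorphism. By induction, $\DT=N/(N*A_+)$.

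The left action descends to $\DT$, and \eqref{quot} is the required isomorphism. The embedding in the theorem is the composition $\PT=N^{\nil}\subseteq N\to\DT$. The decompositions $N=A\otimes\PT=Q\otimes A$ and $\DT\cong Q$ are isomorphisms of sheaves, so all statements pass to sections over $S_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
We use model (II). By invariance under scalars, the invariant complex does not involve $I$ or $dI$, so $\res$ identifies $N_n$ with $A_n$. Let $1\in N_0$ and apply Lemma \ref{loc}(i) to the central cocharacters of weight $1$ and $-1$. For the first, $Y^{<0}=0$. For the second, $Y^{<0}=V$ and $\varepsilon=\det f(B)$. Hence
$$
g*1=g, \qquad 1*g=\tau(g).
$$
So $N=A\otimes\C$, and \eqref{right} holds with $\PT$ replaced by the trivial module $\C$. The rest of the previous proof applies, with any graded complement $\fm$ of $\fk^f_+$ in $\fe_+$.
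\end{proof}

\begin{proof}[Proof of Corollary \ref{hidden}]
By \eqref{kn}, we have $\fe/\fk^f=\fe_+/\fk^f_+\oplus\fe_0/\fk^f_0$. Choose a complement of $\fk_0^f$ in $\fe_0$. By the PBW theorem, the vacuum module is $\Sym(\fm)\otimes\Sym(\fe_0/\fk_0^f)$, and the $\fe_+$-submodule generated by the vacuum is $U(\fe_+)\otimes_{U(\fk_+^f)}\C\cong\Sym(\fm)$. This is $M^f$ by Theorem \ref{points}. The character is computed in Appendix \ref{app}.
\end{proof}

\appendix

\section{Characters} \label{app}

Let $t_i$ be the weight of $x_i$, where $t_1t_2t_3t_4=1$, and let $q$ be the weight of $z$. Characters are taken with signs and are defined as rational functions by localization. We write $[t]:=t^{1/2}-t^{-1/2}$. For $n\neq0$, the character of $\fe_n$ is $q^n\mathsf F$, where
$$
\mathsf F:=\frac{\sum_{i=1}^4(t_i^{-1}-t_i)}{\prod_{i=1}^4(1-t_i)}=\frac{[t_1t_2][t_1t_3][t_2t_3]}{[t_1][t_2][t_3][t_4]}.
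$$

\subsection*{The five-fold symmetry}

Let $f=x_4$. An even element $\eta+gz\partial_z$ of $\fe_0$ lies in $\fk^f_0$ exactly when $\eta$ is tangent to $x_4=0$. An odd element $\omega+dg\wedge dz/z$ lies in $\fk^f_0$ exactly when $g$ is constant on $x_4=0$. So $\fe_0/\fk_0^f$ has even part $\O(\C^3)\partial_4$ and odd part $\O(\C^3)/\C$. Therefore
$$
\ch(\fe/\fk^f)=1+\frac{t_4^{-1}-1}{(1-t_1)(1-t_2)(1-t_3)}+\mathsf F\sum_{n\geqslant1}(1-t_4^n)\,q^n.
$$
Summing the geometric series gives the formula of Corollary \ref{hidden}, with $(s_1,\ldots,s_5)=(t_1,t_2,t_3,t_4q,q^{-1})$.

\subsection*{Nekrasov's formula}

Suppose $f$ has weight $y$. By Theorem \ref{points}, the character of $M^f$ is $\Exp(\mathsf F\sum_{n\geqslant1}(1-y^n)q^n)$, where $\Exp$ is the plethystic exponential. Replacing $q$ by $y^{-1/2}q$, we obtain
\begin{equation} \label{nek}
\Exp\bigg(\frac{[t_1t_2][t_1t_3][t_2t_3][y]}{[t_1][t_2][t_3][t_4][y^{\frac12}q][y^{\frac12}q^{-1}]}\bigg).
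\end{equation}
Each coefficient of the Nekrasov genus is a Laurent polynomial in $y^{1/2}$, so the cases $f=x_4^r$ determine it. This recovers the formula of \cite{KR}.

\subsection*{The vertex}

Let $\cF=I_C$ for a toric Cohen-Macaulay curve $C$. Take the minimal $\Z^3$-graded resolution and homogeneous lifts of its entries. At a torus fixed point, $V$ is $\Z^3$-graded. The vector $I_i$ has the degree of the $i$th generator of $I_C$. The covector $J_j$ is non-zero only in degree $d_j-(1,1,1)$, where $d_j$ is the degree of the $j$th syzygy.

The degree $d_j-(1,1,1)$ does not occur in $I_C$, since otherwise the Koszul complex computing $\mathrm{Tor}(I_C,\C)$ would be exact in degree $d_j$. Hence $J=0$ on the DT fixed locus and $I=0$ on the PT fixed locus. So the fixed loci are those of the subschemes and stable pairs with underlying curve $C$.

Let $F_0$ and $F_1$ be the characters of the generators and syzygies. The virtual tangent space is $\mathsf T-t_4\overline{\mathsf T}$, where
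$$
\mathsf T=(t_1^{-1}+t_2^{-1}+t_3^{-1}-1)V\overline V+\overline F_0V+t_4F_1\overline V.
$$
This is the 3-fold vertex character of $\O_C+V$ minus that of $\O_C$. So the characters of $\DT$ and $\PT$ are the two $K$-theoretic vertices, each divided by the contribution of $C$.

Here $\widehat\O^{\vir}$ is normalized by placing $\Omega^j\otimes t_4^{j-d/2}$ in degree $j-d$, where $d=2n^2+(a+b)n$ is the dimension of the quotient. With this normalization, the left action of $A_k$ shifts weights by $t_4^{-k/2}$ and parity by $k$. Theorem \ref{main} therefore shows that the ratio of the two vertices is \eqref{nek}, with $y=t_4$ and $q$ replaced by $-q$. This is the vertex correspondence of \cite{NO, KLT}.

\begin{thebibliography}{FHHSY}
\bibitem[BKLT]{BKLT} A.~Bojko, N.~Kuhn, H.~Liu, and F.~Thimm, \emph{Wall-crossing for equivariant DT4 invariants}, arXiv:2608.23515.
\bibitem[BR]{BR} D.~Butson and M.~Rap\v{c}\'ak, \emph{Perverse coherent extensions on Calabi-Yau threefolds and representations of cohomological Hall algebras}, preprint (2023).
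\bibitem[Cao]{Cao} Y.~Cao, \emph{Cohomological Hall algebra of affine four-space}, arXiv:2612.45757.
\bibitem[CKM]{CKM} Y.~Cao, M.~Kool, and S.~Monavari, \emph{$K$-theoretic DT/PT correspondence for toric Calabi-Yau 4-folds}, arXiv:1906.07856.
\bibitem[D1]{D1} B.~Davison, \emph{The integrality conjecture and the cohomology of preprojective stacks}, J.~Reine Angew.~Math.~804 (2023), arXiv:1602.02110.
\bibitem[D2]{D2} B.~Davison, \emph{Affine BPS algebras, W algebras, and the cohomological Hall algebra of $\mathbb A^2$}, preprint (2022).
\bibitem[DM]{DM} B.~Davison and S.~Meinhardt, \emph{Cohomological Donaldson-Thomas theory of a quiver with potential, and quantum enveloping algebras}, Invent.~Math.~221 (2020).
\bibitem[DR]{DR} B.~Davison and A.~T.~Ricolfi, \emph{The local motivic DT/PT correspondence}, arXiv:1905.12458.
\bibitem[FHHSY]{FHHSY} B.~Feigin, K.~Hashizume, A.~Hoshino, J.~Shiraishi, and S.~Yanagida, \emph{A commutative algebra on degenerate $\mathbb{CP}^1$ and Macdonald polynomials}, J.~Math.~Phys.~50 (2009).
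\bibitem[GLY]{GLY} D.~Galakhov, W.~Li, and M.~Yamazaki, \emph{Shifted quiver Yangians and representations from BPS crystals}, JHEP (2021).
\bibitem[HP]{HP} F.~Hahner and N.~M.~Paquette, \emph{Twisting BFSS \& IKKT}, arXiv:2602.22318.
\bibitem[Kac]{Kac} V.~G.~Kac, \emph{Classification of infinite-dimensional simple linearly compact Lie superalgebras}, Adv.~Math.~139 (1998).
\bibitem[KLT]{KLT} N.~Kuhn, H.~Liu, and F.~Thimm, \emph{The 3-fold $K$-theoretic DT/PT vertex correspondence holds}, arXiv:2311.15697.
\bibitem[KR]{KR} M.~Kool and J.~V.~Rennemo, \emph{Proof of a magnificent conjecture}, preprint (2025).
\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson-Thomas invariants}, Commun.~Number Theory Phys.~5 (2011).
\bibitem[Lau]{Lau} G.~Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $\mathcal D$-modules filtr\'es}, Lecture Notes in Math.~1016, Springer (1983).
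\bibitem[Mas]{Mas} D.~B.~Massey, \emph{A little microlocal Morse theory}, Math.~Ann.~321 (2001), arXiv:math/0006185.
\bibitem[MR]{MR} S.~Meinhardt and M.~Reineke, \emph{Donaldson-Thomas invariants versus intersection cohomology of quiver moduli}, J.~Reine Angew.~Math.~754 (2019), arXiv:1411.4062.
\bibitem[Nek]{Nek} N.~Nekrasov, \emph{Magnificent four}, arXiv:1712.08128.
\bibitem[NO]{NO} N.~Nekrasov and A.~Okounkov, \emph{Membranes and sheaves}, arXiv:1404.2323.
\bibitem[O]{O} A.~Okounkov, \emph{Lectures on $K$-theoretic computations in enumerative geometry}, IAS/Park City Math.~Ser.~24 (2017).
\bibitem[OT]{OT} J.~Oh and R.~P.~Thomas, \emph{Counting sheaves on Calabi-Yau 4-folds, I}, Duke Math.~J.~172 (2023).
\bibitem[PaT]{PaT} T.~P\u adurariu and Y.~Toda, \emph{The local categorical DT/PT correspondence}, arXiv:2211.12178.
\bibitem[RSW]{RSW} S.~Raghavendran, I.~Saberi, and B.~R.~Williams, \emph{Twisted eleven-dimensional supergravity}, arXiv:2111.03049.
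\bibitem[Sai]{Sai} M.~Saito, \emph{Modules de Hodge polarisables}, Publ.~RIMS 24 (1988).
\bibitem[SV]{SV} O.~Schiffmann and E.~Vasserot, \emph{Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ.~Math.~IH\'ES 118 (2013).
\bibitem[Tel]{Tel} C.~Teleman, \emph{The quantization conjecture revisited}, Ann.~of Math.~152 (2000).
\end{thebibliography}

\end{document}
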